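\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}\newcommand{\bM}{\mathbf M}
\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}
\newcommand{\sL}{\mathsf L}\newcommand{\sa}{\mathsf a}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Cov}{Cov}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Wolf's conjecture for the anisotropic KPZ equation\\ in $2+1$ dimensions at small noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the KPZ equation in $2+1$ dimensions with an arbitrary indefinite quadratic nonlinearity and a spatially smooth noise of small but fixed strength. No exact formula or explicit invariant measure is known for this equation.

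We prove: (1) There is a stationary solution whose height differences have logarithmic variance. (2) On length scale $L$ and time scale $L^2/\sqrt{\ln L}$ it converges to the Edwards--Wilkinson equation, and so at fixed time to a Gaussian free field. (3) The limiting coefficients satisfy two universal relations.
\end{abstract}

\tableofcontents

\section{Introduction}
On the basis of a one-loop computation, Wolf \cite{Wol} predicted that a growing two-dimensional surface whose speed is a saddle-shaped function of the slope behaves at large scales like the solution of a linear equation. Borodin and Ferrari \cite{BF} constructed an exactly solvable model of this anisotropic KPZ (AKPZ) class. They proved that its fluctuations are logarithmic and given by the Gaussian free field, and they proposed that the same holds throughout the class.

The later confirmations known to us rest on exact formulas or on an explicit invariant measure. Here we prove the prediction for the equation that Wolf considered, where neither is available.

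\subsection{The growth model}
Let $Q$ be a symmetric $2\times2$ matrix with $\det Q<0$, and write $Q(p)=p\cdot Qp$. Let $\xi$ be space-time white noise, convolved in space with a smooth, even, compactly supported function of integral one. We consider
\begin{equation}\label{kpz}
\partial_th=\Delta h+Q(\nabla h)+\sigma\xi,\qquad (x,t)\in\R^2\times\R .
\end{equation}
The form $Q$, the mollifier and $\sigma$ stay fixed as the scale of observation grows.

A \emph{stationary solution} is a random solution, defined up to an additive constant and possibly on an enlarged probability space, with two properties. Its joint law with $\xi$ is invariant under space-time translations, and its past is independent of the future noise.

\subsection{Logarithmic fluctuations and the scaling limit}
\begin{thm}\label{thm1}
There is $\sigma_0>0$, depending on $Q$ and the mollifier, such that for $0<\sigma<\sigma_0$ equation \eqref{kpz} has a stationary solution $h$ with
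\[
\E\big(h(x,t)-h(0,t)\big)^2\sim\frac{\Theta}{2\pi}\ln|x|,\qquad |x|\to\infty,
\]
for a constant $\Theta\in(0,\infty)$.
\end{thm}

\begin{thm}\label{thm2}
For this solution there are a positive definite matrix $\nu$ and a number $D>0$ such that, as $L\to\infty$, the field $h(Lx,L^2t/\sqrt{\ln L})$ converges to the stationary solution of the Edwards--Wilkinson equation
\begin{equation}\label{ew}
\partial_tH=\nabla\cdot\nu\nabla H+\sqrt D\times(\text{space-time white noise}).
\end{equation}
The convergence holds in law and for second moments, jointly at finitely many times, against Schwartz functions of $x$ with integral zero. Moreover $\Theta=D/\sqrt{\det\nu}$ and
\begin{equation}\label{univ}
\tr(\nu^{-1}Q)=0,\qquad D\,|\det Q|=4\pi(\det\nu)^{3/2}.
\end{equation}
\end{thm}

The first relation in \eqref{univ} is Wolf's fixed point. It is not assumed of the bare equation: the viscosity adjusts itself until the relation holds. We do not treat large $\sigma$, uniqueness of the stationary solution, or general initial data.

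\subsection{Universality class}
Toninelli \cite{Ton} proved that dimer Gibbs measures are stationary for the dynamics of \cite{BF}. Domino shuffling is treated in \cite{CT}, and \cite{BT} explains why preserving such measures forces the AKPZ signature.

For $Q=\mathrm{diag}(1,-1)$, a Fourier truncation of the nonlinearity makes the free field invariant. In that setting Cannizzaro, Erhard and Toninelli proved logarithmic superdiffusivity \cite{CET1}, and an Edwards--Wilkinson limit when the coupling vanishes with the scale \cite{CET2}. These are the closest earlier results. Superdiffusive limits at fixed coupling have since been obtained for two-dimensional Burgers-type equations and exclusion processes \cite{CMT,CKM,Mou}, again from an explicit invariant measure. Without one, Gaussian limits are known for the isotropic equation at vanishing coupling \cite{CSZ} and in dimension at least three \cite{MU}.

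\subsection{Other connections}
The proof is a renormalization group argument. Its small-field part separates marginal from contracting terms, in the spirit of \cite{BS}. The use of H\"older norms and sparse bad blocks follows the work of Bricmont--Kupiainen \cite{BK} and Sznitman--Zeitouni \cite{SZ} on random media.

Two features of \eqref{kpz} control the large fields. First, an indefinite $Q$ admits upper and lower barriers that are infinite on a given small region. An isolated bad block therefore has little effect, whatever happens inside it. Second, the solution depends smoothly on its data, uniformly in the noise and in the scale, by an argument of Tevzadze \cite{Tev}. This turns a small effect into a smooth one, which the perturbative analysis can absorb.

\medskip\noindent\textbf{Outline.} Section~\ref{s2} sets up an induction over scales. Section~\ref{s3} treats small fields, Section~\ref{s4} large fields, and Section~\ref{s5} the flow of the couplings. The theorems are proved in Section~\ref{s6}.

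\section{Coarse graining}\label{s2}
Multiplying $h$ by a constant, we assume $\det Q=-1$. Points are written $z=(x,t)$. Two points are \emph{within distance} $c$ if their space and time coordinates both differ by at most $c$. Their \emph{parabolic distance} is $|x-x'|+|t-t'|^{1/2}$.

\subsection{Nonlinear expectations}
Let $Y$ be the convolution of $\sigma\xi$ with the heat kernel, smoothly and evenly cut off at distance one. Then $Y^\flat=\sigma\xi-(\partial_t-\Delta)Y$ is smooth. A solution of \eqref{kpz} means that $w=h-Y$ is a classical solution of
\begin{equation}\label{pde}
\partial_tw=\Delta w+Q(\nabla w+\nabla Y)+Y^\flat .
\end{equation}
Fix the noise. Let $B$ be a Brownian motion and $X_s=(x+\sqrt2B_s,t-s)$. Let $\theta$ be a bounded stopping time before which the coefficients of \eqref{pde} are bounded along $X$, and let $\Xi$ be a bounded terminal value. Put $\cE_\theta[\Xi]=Y(z)+y_0$, where
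\[
y_s=\Xi-Y(X_\theta)+\int_s^\theta\big(Q(\pi+\nabla Y(X))+Y^\flat(X)\big)\,du-\sqrt2\int_s^\theta\pi\,dB .
\]
By \cite{Kob}, this backward equation has a unique solution with $y$ bounded. The functional $\cE_\theta$ is monotone, commutes with adding constants, has the tower property, and is continuous under bounded almost sure convergence. By It\^o's formula, every solution satisfies $h(z)=\cE_\theta[h(X_\theta)]$.

\begin{lem}\label{smooth}
The $j$th derivative of $\cE_\theta$ on $L^\infty$ is bounded by a constant that depends only on $j$ and $Q$.
\end{lem}
\begin{proof}
The martingale $\int\pi\,dB$ is in BMO, so a Girsanov transformation \cite{Kaz} absorbs the terms linear in a perturbation. The change caused by adding $\tilde\Xi$ to $\Xi$ then solves $\tilde y_s=\tilde\Xi+\int_s^\theta Q(\tilde\pi)-\sqrt2\int_s^\theta\tilde\pi\,d\tilde B$.

Let $\|\tilde\pi\|_*^2=\sup_s\|\tilde\E_s\int_s^\theta|\tilde\pi|^2\|_\infty$. Map $\tilde\pi$ to the integrand in the martingale representation of $\tilde\Xi+\int Q(\tilde\pi)$. This map is quadratic, and by It\^o's formula its image has norm at most $C(\|\tilde\Xi\|_\infty+\|\tilde\pi\|_*^2)$. Its fixed point is therefore analytic in complex $\tilde\Xi$ on a ball of fixed radius. Cauchy's estimates finish the proof.
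\end{proof}

\subsection{Levels and stopping rules}
Each level $i\ge0$ has a time unit $\tau_i$, a positive matrix $\nu_i$, a noise strength $\e_i$ and a random reference height $\chi_i$. Put $\lambda_i=(\det\nu_i)^{-1/2}$ and $L_i=(\tau_i/\lambda_i)^{1/2}$. In the \emph{units of level $i$}, time is divided by $\tau_i$, $x$ is replaced by $(\tau_i\nu_i)^{-1/2}x$, and heights are multiplied by $\lambda_i$. The nonlinearity becomes
\[
Q_i=\lambda_i^{-1}\nu_i^{-1/2}Q\nu_i^{-1/2},\qquad \det Q_i=-1 .
\]
Each level has a time grid of mesh $\tau_i$, contained in the previous grid and otherwise uniformly random. We condition on the grids and take the current one to be $\Z$. A \emph{slab} is a set $\R^2\times[m,m+1)$ with $m\in\Z$.

Levels are grouped in \emph{cycles} of $I$ steps, and multiples of $I$ are \emph{base levels}. During a cycle, $\e$ is the smallest noise strength met at a base level so far, and
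\[
M=\lceil\e^{-\delta}\rceil,\quad R=\ln^2\e,\quad r=M^{-b},\quad\kappa=\e^{30},\quad I=2\lceil2000/\delta\rceil,\quad\bM=M^I .
\]
We take $\tau_0=1$ and $\tau_{i+1}=M^2\tau_i$.

The constants are fixed in the following order: an exponent $a$ in Section~\ref{s3}, a large multiple $b$ of $3$, a small $\delta$, and finally $\sigma_0$. An exponent $C$ in $M^C$ never depends on $\delta$, so $M^C\le\e^{-1/100}$. A quantity is \emph{negligible} if it is $O(\e^A)$ for every $A$. An example is $e^{-R}$.

At level $0$, the stopping rule started at $z$ is the exit time from $\{(y,s):|y-x|<R,\ s>\lfloor t\rfloor-1\}$. At level $i+1$, we repeat the rule of level $i$ until a step ends outside the cylinder
\[
C(z)=\{(y,s):|y-x|<R,\ s\ge\lfloor t\rfloor-1+M^{-2}\}.
\]
At each level, a step from $z$ ends in the \emph{range} $U(z)=\{|y-x|\le2R,\ \lfloor t\rfloor-1\le s\le t\}$, at a point where
\[
\beta_z(y,s):=2|y-x|^2/R^2+2(t-s)\ge1 .
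\]
If $\theta$ is the rule of level $i$, define, in the units of that level,
\[
T[u](z)=\cE_\theta[(\chi_i+u)(X_\theta)]-\chi_i(z).
\]
For every solution $h$, the function $h-\chi_i$ is a fixed point of $T$. Lemma~\ref{smooth} gives, for all bounded $u$ and every realization of the noise,
\begin{equation}\label{det}
|D^jT[u](u_1,\dots,u_j)|\le C_j\lambda_i^{1-j}\textstyle\prod_l\sup|u_l|,\qquad j\ge1 .
\end{equation}

For $\phi$ with values in $(-\infty,\infty]$, let $T[\phi]$ be the supremum of $T[u]$ over bounded $u\le\phi$. We call $\phi$ a \emph{barrier at $z$ with margin} $c\ge0$ if $T[\phi](z)\le\phi(z)-c$. A minimum of functions is a barrier at $z$ if the one that is smallest at $z$ is.

The tower property gives the \emph{comparison principle}. Iterate the rule from $z$ and stop at the end of some step. If $\phi$ is a barrier wherever a step starts, and the terminal value is at most $\chi_i+\phi$, then its nonlinear expectation is at most $(\chi_i+\phi)(z)$. To reduce to bounded $\phi$, take the minimum with $Y-\chi_i+Ct+C'$.

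Our upper barriers use directions in which $Q<0$. Each has a mirror image, a lower barrier using directions in which $Q>0$. We write out only the upper ones.

\subsection{Effective maps}
For $t\neq t'$ let $j$ be the lowest level at which the two times share a slab. In the units of level $i$, put $d(t,t')=(\tau_j/\tau_i)^{1/2}$ if $j\ge1$, and $d(t,t')=|t-t'|^{1/2}$ if $j=0$. Let $d(z,z')=\min(1,|x-x'|+d(t,t'))$.

Let $\cB(s,s')$ be the set of functions with
\[
|u(z)-u(z')|\le s\,d(z,z')^{1/2}+s'\kappa
\]
whenever $z,z'$ lie in a common range. Such a function is the sum of a \emph{H\"older part} in $\cB(s,0)$ and a \emph{rough part} of size at most $s'\kappa$. Let $[u]$ be the least $s$ with $u\in\cB(s,s)$, and put $\|u\|=\sup|u|+[u]$. After $l$ steps of a cycle we use the domain $\cB_l=\cB(r,2^{-l}r^{3/2})$.

Put $\varsigma=t-\lfloor t\rfloor+1$ and $Pu(\cdot,t)=e^{\varsigma\Delta}u(\cdot,\lfloor t\rfloor-1)$. We condition the heat kernel in $P$ on $|y-x|\le R$. This has a negligible effect in all that follows.

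An \emph{effective map} is $T^*=P+F$, where $F$ is a random smooth map from $\cB_l$ to functions with finite norm $\|\cdot\|$, with these properties.
\begin{itemize}
\item $F[u](z)$ depends only on $u|_{U(z)}$ modulo constants, and on the noise within distance $R^2$ of $z$.
\item The dependence on the noise commutes with translations of space, integer translations of time, and $x\mapsto-x$.
\item $D^5F$ is bounded by some power of $1/\e$.
\end{itemize}
Write $F_j=D^jF[0]/j!=\bar F_j+\tilde F_j$ with $\bar F_j=\E F_j$. Operator norms are taken from $[\cdot]$ to $\|\cdot\|$. The noise strength is defined by
\[
\e_i^2=\sum_{m\in\Z}\int\Cov\big(F_0(0,0),F_0(x,m)\big)\,dx .
\]
By symmetry $\bar F_1$ annihilates linear functions of $x$. With $q_A=x\cdot Ax+2t\tr A$, we require the \emph{normalization}
\begin{equation}\label{norm}
\begin{gathered}
|\bar F_0|\le\e^{5/2},\quad|\bar F_1q_A|\le\e^{5/2}|A|,\quad|\bar F_2(p,p)-Q_i(p)|\le\e^{1/5}|p|^2\quad\text{for }t\in\Z,\\
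|\bar F_2(p,p)-\varsigma Q_i(p)|\le M^{-1}|p|^2\quad\text{for all }t .
\end{gathered}
\end{equation}
Here $p$ also denotes the function $p\cdot x$.

For $n\in\{3,4\}$ and $0=j_1=j_2\le\dots\le j_n\le2$, let $\mathcal K_{\mathbf j}$ be the supremum of the joint cumulant of $\tilde F_{j_1},\dots,\tilde F_{j_n}$, paired with $n$-linear forms of norm one on their restrictions to $n$ unit cubes. Let $N_1,N_2,\dots$ be the almost sure bounds on the following quantities, in this order:
\begin{gather*}
\|\bar F_2\|,\quad\|\bar F_3\|,\quad\sup_{\cB_l}\|D^4F\|,\quad\e^{-1}\|\tilde F_j\|\ \ (j=0,1,2,3),\\
\e^{-2}\|\bar F_0\|,\quad\e^{-2}\|\bar F_1\|,\quad\e^{-n-1}\mathcal K_{\mathbf j}.
\end{gather*}
The cumulants are ordered by $n$, and then by $\sum j_l$. We call $F$ \emph{admissible} if \eqref{norm} holds and $N_\alpha\le M^{a_\alpha}$ for all $\alpha$. The exponents $a_\alpha$ are absolute, $a_1=1/2$, and $a=1+\max a_\alpha$. In particular,
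\begin{equation}\label{lip}
\|DF[w]\|\le M^a(\e+[w]).
\end{equation}

The next three sections prove the following by induction on the level.

\begin{prop}\label{main}
For small $\sigma$ the levels can be constructed so that:

(a) $\lambda_i\nu_i$ stays in a fixed compact set of positive matrices, $\e_i\le\lambda_i\le2$, $\e_i^{-2}\asymp\sigma^{-2}+\ln L_i$, and $\e_i=(1+o(1))\e$.

(b) Every level has an admissible effective map. At base levels its derivatives satisfy \eqref{det} for $1\le j\le4$.

(c) At a base level each point is \emph{good} or \emph{bad}, according to the noise within distance $R^2$. A unit cube contains a bad point with probability at most $\bM^{-1000}$. At a good point, $T=T^*$ on $\cB_0$ and the wall property {\rm(W)} of Section~\ref{s41} holds.
\end{prop}

The reference $\chi_i(z)$ will also depend only on the noise within distance $R^2$ of $z$.

\section{Small fields}\label{s3}
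We now pass from an admissible $F$ at level $i$ to one at level $i+1$. Primes refer to the new level. We compute in the old units, and keep $\nu'=\nu_i$ until Section~\ref{s33}.

\subsection{The new effective map}
Fix $z$, and let time $0$ be the bottom of its new range, so that $M^2\le t<2M^2$. For data $f$ on the slab $0\le s<1$, let $\cP f$ equal $f$ on that slab and $e^{s\Delta}f(\cdot,0)$ afterwards. For $s\ge1$ put
\[
\cG f(\cdot,s)=f(\cdot,s)+\sum_{1\le m\le s-1}e^{(s-m)\Delta}f(\cdot,m),
\]
and put $\cG f=0$ for $s<1$. The problem $w=T^*[w]$ with data $f$ reads $w=\cP f+\cG F[w]$. Since $\|\cG f\|\le CM^2\|f\|$, the bound \eqref{lip} gives a solution $\cS[f]$ by contraction.

To make $\cS[f](z)$ local, cut $F$ off between the radii $1.5MR$ and $1.6MR$ around $x$, and project the argument of $f$ onto the disc of radius $1.7MR$. Running the contraction with weights $e^{-|y-x|/M}$ shows that this changes $\cS[f]$ and its first four derivatives negligibly on the old range of $z$. As $\kappa$ is a power of $\e$, the change is also negligible in $\|\cdot\|$.

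Define
\[
g(z)=\cS[0](z),\qquad\chi'=\chi_i+g,\qquad T^{*\prime}[u](z)=\cS[g+u](z)-g(z).
\]
Then $\|g\|\le\e M^C$ in both the old and the new norm, and
\begin{equation}\label{Fnew}
F'[u]=\cP g+\cG\big(F[\cS[g+u]]-F[\cS[0]]\big).
\end{equation}

Suppose $[u]'\le1$. The H\"older part of $u$ has old norm at most $R^CM^{-1/2}$ on the initial slab. Afterwards,
\begin{equation}\label{heat}
|\nabla^j\cP u(\cdot,s)|\le CM^{-1/2}s^{1/4-j/2},\qquad j\ge1,\ s\ge1 .
\end{equation}
Two consequences will be used later. For $r^{4/3}\le s\le r$ and $2^{-I}r^{3/2}\le s'\le r^{3/2}$,
\begin{equation}\label{dom}
u\in\cB'(s,s'/2)\ \Longrightarrow\ \cS[g+u]\in\cB(M^{-2/5}s,\tfrac34s').
\end{equation}
On the old range of $z$,
\begin{equation}\label{contr}
[\cS[g+u]-\cS[g+\tilde u]]\le M^{-1/2}[u-\tilde u]' .
\end{equation}
Finally, heat kernel estimates give the following bound for the new norm at time $t$:
\begin{equation}\label{out}
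\|\cG f\|'\le C\sum_{1\le m\le t-1}\Big(\frac{M^2}{t-m}\Big)^{1/4}\sup|f(\cdot,m)|+CM^{1/2}\sup_{s\ge M^2}\|f\|_{\text{slab of }s}.
\end{equation}

\subsection{Contraction}
We claim that, outside an event of negligible probability near any given point,
\begin{equation}\label{rec}
N'_\alpha\le\mathsf t\,N_\alpha+S_\alpha,\qquad S_1\le C,\quad S_\alpha\le\Big(M+\sum_{\gamma<\alpha}N_\gamma\Big)^C .
\end{equation}
Here $\mathsf t=M^{-1/10}$ if $i$ is a base level and $\mathsf t=R^C$ otherwise, and the exponent in $S_\alpha$ is absolute.

Differentiate \eqref{Fnew}. For $j\ge1$, the leading term in $F'_j$ is
\[
\cL_jF_j=\cG F_j(\cP\,\cdot,\dots,\cP\,\cdot).
\]
For $j=0$ it is $\cL_0F_0=\cP\cG F_0$, with $\cG$ run from one new time unit earlier. For $D^4F'$ it is $\cL_4$ applied to $D^4F$ along the solution. Every other term either involves only earlier members of the list $N_\alpha$, or has an extra factor $\e M^C$ or $M^{a+3}r$. In the mean values $\bar F'_0,\bar F'_1$, the terms linear in the $\tilde F_j$ drop out. This accounts for $S_\alpha$, and it remains to estimate the operators $\cL_j$.

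\emph{The first step.} The term $m=1$ of \eqref{out} is the only one that sees the initial slab. It costs at most $R^C$ times the norm of $F_j$. If all arguments are H\"older, it costs $R^CM^{-1/2}$ times that norm. At a base level, a rough argument contributes at most $\kappa\e^{-4}$, by \eqref{det}. This is the only difference between the two values of $\mathsf t$.

\emph{Degrees three and four.} By \eqref{heat} and \eqref{out}, the terms $m\ge2$ contribute a factor
$R^C\sum_m(M^{-1/2}m^{-1/4})^3\le R^CM^{-1}$.

\emph{Means.} Expand $\cP u$ on each range in its caloric Taylor polynomial. In $\bar F_2$, the linear terms give $C\sum_mM^{-1}m^{-1/2}\le C$ by \eqref{norm}, and the remainder gives $R^CM^{-1}\|\bar F_2\|$. In $\bar F_1$, the polynomial of degree two gives $C\e^{5/2}$, and the remainder gives $R^C\sum_mM^{-1/2}m^{-5/4}\|\bar F_1\|$. The last term of \eqref{out} gives a factor $R^CM^{-1/2}$. Also $|\cL_0\bar F_0|\le M^2\e^{5/2}$.

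\emph{Centered terms of degree $j=1,2$.} The times $2\le m\le M^{1/3}$ contribute a factor $R^CM^{-1/4}$ by \eqref{heat}. Consider a dyadic range $m\asymp m_1\ge M^{1/3}$. Its contribution at an integer time beyond $M^2/2$ has the form
\[
\int\mathsf k(x;y_1,\dots,y_j)\textstyle\prod_lu_l(y_l,0)\,dy,
\]
where $\mathsf k$ is obtained by inserting heat kernels into $\tilde F_j$. Each inserted kernel has $[\cdot]\le R^Cm_1^{-3/2}$.

Thus $\mathsf k$ is a sum over unit cells of centered terms with dependence range $2R^2$, whose squared bounds add up to $R^Cm_1^{2-3j}M^{-4}\|\tilde F_j\|^2$. It is negligible outside a set of volume $R^CM^2m_1^{j-1}$. By Hoeffding's inequality and a union bound over a net of points,
\[
\|\mathsf k(x;\cdot)\|_{L^1}\le R^Cm_1^{-j/2}\|\tilde F_j\|
\]
outside an event of negligible probability. The ranges below $M^2/2$ are afterwards smoothed by the heat flow, and give $R^CM^{-1/6}$. For the others the new norm costs a factor $M^{1/2}$, and they give $R^CM^{-1/2}$.

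\emph{The noise.} The field $\cL_0\tilde F_0$ is smooth on the new scale. It is a sum over unit cells with slowly varying weights of order $M^{-2}$. Group the cells in boxes of width $M^{1/4}$ and duration $M^{1/2}$. The unweighted sum over a box has variance at most $CM(\e^2+R^CM^{-1/4}\|\tilde F_0\|^2)$. Bernstein's inequality gives
\[
\|\cL_0\tilde F_0\|'\le R^C(\e+M^{-1/8}\|\tilde F_0\|)
\]
outside an event of negligible probability. The integrated covariance is preserved by $\cL_0$, so $\e_{i+1}=\e_i(1+O(\e M^C))$.

\emph{Cumulants.} For $j\le2$, $\tilde F'_j$ is a deterministic linear function of $\tilde F_0,\dots,\tilde F_j$, up to $O(\e^2M^C)$. A single cell contributes to $\cL_j\tilde F_j$ with weight at most $R^CM^{-2}$ if $j=0$, and $R^CM^{-1/2}$ otherwise. A cumulant vanishes unless its cells form a cluster, and there are $R^CM^4$ clusters. Since $j_1=j_2=0$, the total factor is at most $R^CM^{-1/2}$.

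This proves \eqref{rec}. Choose the exponents $a_\alpha$ successively large. Then after any $l\in[1,I]$ steps of a cycle,
\begin{equation}\label{room}
N_\alpha\le M^{a_\alpha-1/20}.
\end{equation}

\subsection{Normalization and cutoff}\label{s33}
Add to $\chi'$ the function $vt$, where $v=O(\e^2M^C)$ is the value of $\bar F'_0$ at integer times, in the new units. Next write $\bar F_1'q_A=2\tr(BA)$ at integer times, and change to the coordinates in which the diffusion matrix $1+B$ becomes the identity. This defines $\nu_{i+1}$.

The residual values of $\bar F_0'$ and $\bar F_1'q_A$ are $O(\e^3M^C)$, and \eqref{rec} is unaffected. Since $\cP p=p$, the last bound in \eqref{norm} is reproduced, and the third holds with an extra error $\e^{1/2}$. Lemma~\ref{gal} will remove that error.

Finally, let $\vartheta\in[0,1]$ be Lipschitz in $x$ and constant in time on each new slab. Let it vanish within distance $2$ of the points of that slab where one of the two concentration bounds fails, and equal $1$ beyond distance $3$. Replace $F'$ by $\vartheta F'+(1-\vartheta)\E F'$. Now \eqref{room} holds surely, and all averages have changed negligibly. Where $\vartheta<1$ we say that \emph{the cutoff is active}.

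\section{Large fields}\label{s4}
\subsection{Barriers}\label{s41}
A point of a base level is \emph{regular} if $T=T^*$ there on $\cB_0$. A point of a later level in the cycle is regular if its cutoff is inactive and all old points of its range are regular.

Given $\Psi\ge0$, say that $\mathrm D(s,s')$ holds at $z$ if, up to a negligible error,
\[
T[u+\Psi](z)\le T^*[u](z)+\Psi(z)\qquad\text{for all }u\in\cB(s,s').
\]

\begin{lem}\label{transfer}
Let $r^{4/3}\le s\le r$ and $s'=2^{-l}r^{3/2}$. Suppose that $\mathrm D(s,s')$ holds at all old points of $C(z)$, and that the cutoff is inactive at $z$. Then $\mathrm D(s_1,s'/2)$ holds at $z$ at the new level, with $s_1=\min(r,M^{1/3}s)$. In particular, at regular points $T=T^*$ on $\cB_l$ up to a negligible error.
\end{lem}
\begin{proof}
Let $w^*=\cS[g+u]$, and put
\[
\phi(y,t')=Cs_1\exp\Big(\sqrt{1+|y-x|^2/M^2}-R+Ct'/M^2\Big)+\epsilon t',
\]
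where $\epsilon$ is negligible but larger than the errors in $\mathrm D$. By \eqref{dom}, $w^*+\phi\in\cB(s,s')$ near the cylinder. We have $P\phi\le\phi-cM^{-2}\phi$, and by \eqref{lip} the change in $F$ is much smaller than this gain. So $w^*+\phi+\Psi$ is a barrier in $C(z)$. It dominates $g+u+\Psi$ at the bottom and on the sides, and $\phi$ is negligible on the old range of $z$. Apply the comparison principle. For the last statement take $\Psi=0$.
\end{proof}

\begin{lem}\label{taylor}
Let $z$ be regular, $\ell\ge M^{b+1}$, $\varpi\le1$ and $\varpi\ell^{-2}\ge\e^{1/2}$. Suppose that $|\partial_t^j\nabla^k\phi|\le C\varpi\ell^{-2j-k}$ on $U(z)$ for $1\le2j+k\le4$, and that
\[
\partial_t\phi-\Delta\phi-Q_i(\nabla\phi)\ge c\,\varpi\ell^{-2}\quad\text{at }z .
\]
Then $\phi$ is a barrier at $z$ with margin $\frac c2\varpi\ell^{-2}$.
\end{lem}
\begin{proof}
By Taylor's formula and \eqref{norm}, $T^*[\phi]-\phi=-\varsigma(\partial_t\phi-\Delta\phi-Q_i(\nabla\phi))$ up to
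$O(M^{-1}|\nabla\phi|^2+M^{a}\varpi\ell^{-3}+\e M^a)$.
\end{proof}

Steeper functions need a separate hypothesis. Put
\[
\eta=\e^{10},\quad\rho_1=M^{b+2},\quad\gamma=M^{-b-4},\quad\mu=M^{-2b-8},\quad W=M^{2b+10}.
\]
At each base level consider the cone of covectors with $Q(n)\le-c_*|n|^2$, in the original coordinates. Initially $c_*$ is a quarter of the modulus of the negative eigenvalue of $Q$, and it increases by $R^2\eta$ in each cycle. By Proposition~\ref{main}(a) the total increase is small.

Fix a large constant $\Lambda$. Let $\sL(\rho)=-\Lambda\ln\rho$ for $\rho>0$, and $\sL(\rho)=\infty$ otherwise. Let $\sL_\eta$ equal $\sL$ for $\rho\ge2\eta$, and $\infty$ otherwise. The \emph{wall property} at $z$ is the following statement, together with its mirror image.

\medskip\noindent{\rm(W)} \emph{For every unit $n$ in the cone and every $\rho_0\in[\eta,\rho_1]$, the function $\sL(\rho_z)$ is a barrier at $z$ with margin $\mu$, where}
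\[
\rho_z(y,s)=\rho_0+n\cdot(y-x)-\eta|y-x|^2-\gamma(t-s).
\]

\begin{lem}\label{wall}
Assume {\rm(W)} at $z$. Let $\nabla\rho(z)$ lie in the cone and have length in $[\frac12,2]$. Let $|\nabla^2\rho|\le\eta/2$, $|\partial_t\rho|\le\gamma/4$ and $\rho(z)\le\rho_1/2$. Then $\sL_\eta(\rho)$ is a barrier at $z$ with margin $\mu$.
\end{lem}
\begin{proof}
Assume $\rho(z)\ge2\eta$. Let $\rho_z$ have the same value and gradient at $z$ as $\tilde\rho=\rho/|\nabla\rho(z)|$. At the end of a step, $\tilde\rho-\rho_z\ge\min(\eta R^2/4,\gamma/4)\ge4\eta$. So there $\sL_\eta(\rho)\le\sL(\rho_z)-\Lambda\ln|\nabla\rho(z)|$, with equality at $z$.
\end{proof}

For larger $\rho$ we use Lemma~\ref{taylor}. It applies with $\ell=\rho$ and $\varpi=1$ when $\rho|\partial_t\rho|$ and $\rho|\nabla^2\rho|$ are small. Indeed, for $\Lambda$ large the term $-Q_i(\nabla\sL(\rho))\ge c\Lambda^2\rho^{-2}$ dominates $\Delta\sL(\rho)=O(\Lambda\rho^{-2})$.

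\subsection{One bad cluster}
Run a full cycle, ending at a preliminary level $l=I$. Call a point $z$ of this level \emph{sparse} if, within distance $20R$ of $z$, no cutoff of the cycle is active, and the bad points of the base level form a set of diameter at most $3R^2$ in their own units.

Put the origin at one of these bad points. If there is none, take $\Psi=0$ below. Write $d_l$ for the parabolic distance to the origin in the units of step $l$.

\begin{lem}\label{heal}
Let $z$ be sparse. There is a function $\Psi\ge0$, with $\Psi\le C(W/d_0)^{1/2}$ for $d_0\ge CW$, which has the following properties within distance $5R$ of $z$. For $I/2\le l<I$, $\mathrm D(r/2,2^{-l}r^{3/2})$ holds where $d_l\le M^{10}$. For $l=I$, $\mathrm D$ holds on all of $\cB_I$.
\end{lem}
\begin{proof}
\emph{Construction.} Let $\Omega(s,t)$ be the space-time convolution of the one-dimensional heat kernel with $(1+s^4+t^2)^{-5/8}$. It is even in $s$ and decreasing in $|s|$. With $d=1+|s|+|t|^{1/2}$ it satisfies
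\[
\Omega\asymp d^{-1/2},\qquad(\partial_t-\partial_s^2)\Omega\asymp d^{-2}\Omega,
\]
and its derivatives obey the corresponding bounds.

Let $\Phi\ge0$ be smooth and decreasing on $(0,\infty)$, equal to $\sL$ near $0$, and zero on $[1,\infty)$. Fix two independent unit covectors $n_1,n_2$ in the cone. For $n\in\{\pm n_1,\pm n_2\}$ put, in base units,
\[
\rho=n\cdot x-W+t^2/W^3,\qquad\psi_n=A\,\Omega(n\cdot x/W,t/W^2)+\Phi(\rho/W),
\]
with $\psi_n=\infty$ where $\rho<2\eta$. Let $\Psi=\min_n\psi_n$. It is infinite on the bad points, so every point where it is finite is good. At a given point we may take the minimizing $n$ to satisfy $n\cdot x\ge0$. If $d_0\ge CW$, then $\Phi$ vanishes there and $n\cdot x+|t|^{1/2}\asymp d_0$.

\emph{The base level.} We check that $\Psi$ is a barrier for $d_0\le M^{l_0+9}$, where $l_0=2b+10+7b/3$.
\begin{itemize}
\item If $\rho\le\rho_1/2$, use Lemma~\ref{wall}. The $\Omega$ term varies by only $CR/W\ll\mu$ on a range.
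\item If $\rho_1/2\le\rho\le cW$, use Lemma~\ref{taylor} with $\ell=\rho$.
\item Elsewhere, use Lemma~\ref{taylor} with $\ell=\max(W,d_0)$ and $\varpi=(W/\ell)^{1/2}$. Here $Q_i(\nabla\psi_n)\le0$, and for $A$ large the source of $\Omega$ dominates the derivatives of $\Phi$.
\end{itemize}
In the units of step $l_0$ we have $\Psi\asymp r^{7/6}d_{l_0}^{-1/2}$ for $d_{l_0}\ge1$. The margins are therefore at least $r^{7/6}M^{-2l_0-23}$.

\emph{Step $l_0$.} Let $z'$ be a point of that step with $d_{l_0}\le M^8$. For large $b$, the margins just found allow us to add $2r^{5/4}(\beta_{z'}-1)$ to $\Psi$. The references of steps $0$ and $l_0$ differ locally by a constant plus $O(\e M^C)$. Comparison gives $T[\Psi](z')\le\Psi(z')-r^{5/4}$. Since $r^{4/3}\ll r^{5/4}$, this implies $\mathrm D(r^{4/3},2^{-l_0}r^{3/2})$ at $z'$.

\emph{Later steps.} Let $l\ge l_0$ and $M^8\le d_l\le M^{10}$. Such a point is regular. The minimizing $\psi_n$ is smooth there, with
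\[
P\psi_n\le\psi_n-c\psi_nd_l^{-2},\qquad[\psi_n]\le CR\psi_n/d_l .
\]
By \eqref{lip}, and since $M^arRd_l\ll1$, property $\mathrm D(r/2,2^{-l}r^{3/2})$ holds at this point.

Lemma~\ref{transfer} now passes from the points with $d_l\le M^{10}$ to those with $d_{l+1}\le M^8$. The radius grows by a factor $M^{1/3}$ at each step until it reaches $r/2$, which happens before step $I/2$. At the last step it reaches $r$.
\end{proof}

To obtain the next base level, add to the reference the function
\[
e=\begin{cases}T[0]-T^*[0]&\text{at sparse points},\\0&\text{elsewhere}.\end{cases}
\]
The exact map becomes $\hat T[u]=T[u+e]-e$. By Lemma~\ref{heal}, $e$ lies between the lower barrier and $\Psi$, up to a negligible error.

\begin{lem}\label{close}
At a sparse point $z$, $|\hat T[u](z)-T^*[u](z)|\le\e^{400}$ for all $u\in\cB_I$.
\end{lem}
\begin{proof}
We have $\hat T[u](z)-T^*[u](z)=(T[u+e]-T[0])(z)-(T^*[u]-T^*[0])(z)$. Put $l=I/2$. Where $d_l\ge1/4$ we have $\Psi\le\e^{500}$, and if $z$ is such a point Lemma~\ref{heal} gives the claim.

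Otherwise, start from $w_I=u+e$ and go down the steps. Let $w_k$ solve the exact problem of step $k$ in the cylinder of $z$ at step $k+1$, with data $g+w_{k+1}$. Let $w_k^*=\cS[g+w^*_{k+1}]$, with $w^*_I=u$. Define $\tilde w_k$ and $\tilde w^*_k$ in the same way from zero data.

The proof of Lemma~\ref{transfer} shows that, on the range of $z$ at step $k$, $w_k-w_k^*$ and $\tilde w_k-\tilde w^*_k$ lie between the lower barrier and $\Psi$, up to negligible errors. Now $(T[u+e]-T[0])(z)=(w_l-\tilde w_l)(z)$. By monotonicity, this lies between the extreme values of $w_l-\tilde w_l$ over the possible ends of one step of the rule $l$ from $z$. All these points have $d_l\ge1/4$. So there $w_l-\tilde w_l=w_l^*-\tilde w^*_l+O(\e^{500})$. By \eqref{contr}, the latter difference varies by at most $CM^{-I/4}\le\e^{500}$ on the range.
\end{proof}

\subsection{The next base level}
Let $\vartheta$ be a cutoff as in Section~\ref{s33} that vanishes near the points that are not sparse. Define
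\begin{equation}\label{reset}
F=\vartheta(\hat T-P)+(1-\vartheta)\,\E[\vartheta(\hat T-P)].
\end{equation}
Its derivatives satisfy \eqref{det}, and points with $\vartheta=1$ are regular.

We check admissibility. Compare the finite differences of $\hat T$ and $T^*$ of order $j\le4$ with step $\e^{70}$, moving the base point slightly into $\cB_I$ if necessary. By \eqref{det} and Lemma~\ref{close}, at sparse points $D^j\hat T[u]$ differs by at most $\e^{50}$ from an average of $D^jT^*$ near $u$. After division by $\kappa$, the error in the operator norms is at most $\e^{20}$.

Points that are not sparse have probability far below $\e^{100}$. Hence the bounds \eqref{room} persist on $\cB_I$ up to constants. The means, covariances and cumulants change by $O(\e^{10})$, which is allowed in \eqref{norm}.

It remains to enlarge the domain from $\cB_I$ to $\cB_0$. Write $u\in\cB_0$ as a H\"older part $u_0$ plus a rough part $u_1$. By \eqref{det}, the function $s\mapsto D^4F[u_0+su_1]$ is affine up to $O(\kappa^2\e^{-5})$ in the supremum norm. Extrapolating from $|s|\le2^{-I}$ to $s=1$ costs a constant factor, which \eqref{room} allows.

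Call a point $z$ of the new base level \emph{good} if the following holds within distance $100R$. No cutoff of Section~\ref{s33} is active in the last two cycles, and the bad points of each of the last two base levels have diameter at most $3R^2$ in their own units. After the first cycle, we require instead that no cutoff is active and no point of level $0$ is bad.

Two cubes at distance more than $2R^2$ are independent. So the probability that a cube contains a bad point is at most $\bM^{20}\bM^{-2000}$ plus a negligible term. This reproduces the bound in Proposition~\ref{main}(c).

\begin{lem}\label{Wrep}
Property {\rm(W)} holds at good points.
\end{lem}
\begin{proof}
Go back two cycles (one, if there is only one). Let $z_*$ be a bad point of that base level near $z$, if there is one. Of the two functions $\rho_z$ and $\rho_z-\eta^2$, choose one, $\rho$, with $|\rho(z_*)|\ge\eta^2/2$. At each intermediate level we measure $\rho$ in the length unit of that level.

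All intermediate points near $z$ with $|\rho|\le8M\rho_1$ are regular, and the functions $e$ are negligible there. In the earlier cycle this holds because such points are far from $z_*$. In the later cycle it holds because all points of the middle base level are sparse.

We show by induction on the level that $\sL_\eta(\rho)$ is a barrier with margin $\mu/2$ wherever $\rho\le8M\rho_1$. The threshold $2\eta$ is taken in the units of the earliest level.

For $\rho\ge\rho_1/4$ the claim follows from Lemma~\ref{taylor} at every level. For smaller $\rho$ at the earliest level it follows from Lemma~\ref{wall}. The gradient of $\rho$ deviates from $n$ by at most $CR\eta$, so it lies in the earlier cone.

Suppose the claim holds at some level, and let $z'$ be a point of the next level with $\rho\le2\rho_1$. The function $2\mu(\beta_{z'}-1)$ varies by at most $C\mu R/M$ on an old range. So its sum with $\sL_\eta(\rho)$ is an old barrier in $C(z')$. The changes of reference and of height unit cause errors below $\e^{1/2}$. Comparison gives the margin $3\mu/2$ at $z'$.

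At the final level, $\sL(\rho_z)\le\sL_\eta(\rho)$ everywhere, and the two differ by $O(\eta)$ at $z$.
\end{proof}

\subsection{The first level}
Take $\chi_0=Y$ and $\nu_0=1$. Then $T[u](z)$ is the solution of \eqref{pde} in a cylinder with boundary values $u$. Call $z$ good if $|\nabla Y|+|Y^\flat|\le\sigma R$ within distance $100R$. This fails with negligible probability.

Near a good point, the solution with small bounded data is a convergent power series in $(u,\nabla Y,Y^\flat)$. It obeys interior gradient estimates and depends negligibly on the lateral boundary. Define $F$ as in \eqref{reset}, and normalize as in Section~\ref{s33}.

Then $\e_0\sim\sigma$ and all $N_\alpha\le R^C$. For the cumulants, note that $\tilde F_j$ is linear in the Gaussian noise up to $O(\sigma^2R^C)$. Finally, $\sL(\rho_z)+2\mu(\beta_z-1)$ is a classical supersolution of \eqref{pde} on $\{\rho_z>0\}$, which gives (W).

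\section{Flow of the couplings}\label{s5}
The changes of $\nu_i$ and $\e_i$ in one step contain terms that depend on our conventions. We avoid them by using observables on a torus. All objects of level $i$ are local functions of the noise. They therefore make sense, with the same local laws, for periodic noise of period much larger than $R^2L_i$.

\subsection{The one-loop computation}
Let $\mathbb T$ be the square torus of side $KL_i$ in the original coordinates, with $M^{C_1}\le K\le M^{C_1+3}$. Let $\cG$ now run from time $-\infty$. Modulo constants, $[\cG f]\le K^C\|f\|$. So $u=\cG F[u]$ has a unique small solution, which depends on the past with exponential decay. Put
\[
J_m=\int_{\mathbb T}F[u](x,m)\,dx,\qquad\hat\e^2=|\mathbb T|^{-1}\sum_m\Cov(J_0,J_m).
\]
Let $\psi$ solve $\psi=(P+DF[u])\psi$ on the plane for $t\ge1$, with $\psi=q_A$ on the slab before. Define $\hat\nu$ by $2\tr(\hat\nu A)=N^{-1}\E\psi(0,N)$, where $N\in[K^{C_2},K^{C_2+1}]$ is an integer. The constants $C_1,C_2$ are large and do not depend on $\delta$.

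Write $\sa=\frac12\tr Q_i$. Then $Q_i-\sa$ has eigenvalues $\pm\sqrt{1+\sa^2}$.

\begin{lem}\label{loop}
There are $c_1,c_2$, bounded by $M^C$ and independent of $K$ and $N$, such that
\begin{align*}
\hat\e^2&=\e_i^2+\e_i^4\Big(\frac{1+3\sa^2}{8\pi}\ln K+c_1+O(M^{-1})\Big),\\
\hat\nu&=1+\e_i^2\Big(\frac{(Q_i-\sa)Q_i}{8\pi}\ln K+c_2+O(M^{-1})\Big).
\end{align*}
\end{lem}
\begin{proof}
\emph{Expansion.} Put $f_1=\tilde F_0$ and $Z=\cG f_1$. Then $F[u]=f_1+f_2+f_3+O(\e^4K^C)$ and $DF[u]=A_1+A_2+O(\e^3K^C)$, where
\begin{align*}
f_2&=\bar F_0+\tilde F_1Z+\bar F_2(Z,Z),\\
f_3&=\bar F_1Z+\tilde F_2(Z,Z)+\bar F_3(Z,Z,Z)+A_1\cG f_2,\\
A_1&=\tilde F_1+2\bar F_2(Z,\cdot),\\
A_2&=\bar F_1+2\tilde F_2(Z,\cdot)+2\bar F_2(\cG f_2,\cdot)+3\bar F_3(Z,Z,\cdot).
\end{align*}
The correction to $\e_i^2$ consists of the covariances of $f_1$ with $f_2$, of $f_2$ with $f_2$, and of $f_1$ with $f_3$. The first is a third cumulant, of size $\e^4$. In the other two, fourth cumulants contribute $O(\e^5K^C)$, so only pairings remain.

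The correction to $2\tr A$ is $\E[A_2q_A+A_1\cG A_1q_A]$ at an integer time. By reflection symmetry it does not depend on $x$. Starting $\psi$ at time $0$ causes an error $O(\e^2K^C/N)$.

\emph{Power counting.} Each remaining term is a graph with at most one loop, whose lines are factors $\cG$. Terms without a loop do not depend on $K$. Neither do those in which every line of the loop is replaced by the identity part of $\cG$.

Every other term is a sum $|\mathbb T|^{-1}\sum_k$ of an integral over a frequency $\omega\in[-\pi,\pi]$. The integrand does not depend on the torus, and it has Gaussian decay in $k$. Vertices and cumulants are smooth in $(k,\omega)$, because they have finite range.

Put $\varrho=|k|+|\omega|^{1/2}$. Modulo constants, which every vertex annihilates, a line turns a mode of amplitude one at integer times into
\[
\frac{\mathrm ik\cdot x}{\mathrm i\omega+|k|^2}+O(R^C)
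\]
on a range. So each line of the loop costs $\varrho^{-1}$, and lines with $k=0$ are bounded. The linear growth of $\nabla q_A$ acts as one derivative in $k$, which costs another $\varrho^{-1}$.

The total degree is at most $3$, except in two terms of degree $4$. These are the covariance of $\bar F_2(Z,Z)$ with itself, and $4\,\E\bar F_2(Z,\cG\bar F_2(Z,q_A))$.

After integration in $\omega$, an integrand of degree at most $3$ is $O(M^C|k|^{-1})$, with gradient $O(M^C|k|^{-2})$. Its Riemann sum is a constant plus $O(M^CK^{-1}\ln K)$, and the term $k=0$ contributes $O(M^CK^{-2})$.

\emph{The singular parts.} By \eqref{norm}, the two exceptional integrands are
\[
\e_i^4\,\frac{Q_i(k)^2}{2|k|^6}\qquad\text{and}\qquad2\e_i^2\Big(\frac{Q_ik\cdot AQ_ik}{|k|^4}-\frac{Q_i(k)\,Q_ik\cdot Ak}{|k|^6}\Big),
\]
up to relative errors $O(\e^{1/5})$ in the vertices and terms of lower degree. Their averages over the unit circle are $\e_i^4(1+3\sa^2)/4$ and $\frac12\e_i^2\tr((Q_i-\sa)Q_iA)$. The sum over $k\neq0$ multiplies each average by $(2\pi)^{-1}\ln K$, up to a constant and $O(K^{-1})$.
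\end{proof}

In the original units these observables are $\nu_i^{1/2}\hat\nu\nu_i^{1/2}$ and $\hat D=\hat\e^2\lambda_i^{-3}$. \emph{On a given torus, they agree at levels $i$ and $i+1$ up to a relative error $O(\e^{5/2})$.}

Indeed, subtracting the change of reference from $u$ gives a solution of the new effective equation before cutoff, up to a negligible error. The spatial integrals of the two solutions differ by a bounded term and a deterministic drift, so they have the same asymptotic variance. The function $\psi$ solves both linearized equations. Adjusting $q_A$ to the new coordinates changes it only at non-integer times of the initial slab, which has effect $O(\e^3M^C)$. Finally, the cutoffs and \eqref{reset} change $F$ and $DF$ by $O(\e^{10})$ in mean square.

\subsection{Exact solutions and Galilean invariance}
We now exhibit exact solutions that stay close to $\chi_i$. Start \eqref{kpz} from $h_p(x,0)=p\cdot x$, and run it through stages $l=0,\dots,i$.

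In stage $l$ the noise is periodic. Its period is the power of two in $[M^3L_l,2M^3L_l)$, and different stages use independent noise. Stage $l<i$ lasts $M^{10}$ time units of level $l$, and stage $i$ lasts $N=\lceil\e_i^{-6}\rceil$ units. Let $p_l$ denote $p$ in the units of level $l$, and assume $|p_i|\le\e_i^{1/3}$.

Call stage $l$ \emph{perfect} if, on the torus during that stage, no point of the latest base level is bad and no later cutoff up to level $l$ is active. We include in this requirement the short initial part of the stage that level $l$ needs from the previous one. By Proposition~\ref{main}(c), stage $l$ is perfect except with probability $\e_l^{100}$, and these probabilities have a small sum.

\begin{lem}\label{chain}
Suppose all stages are perfect. Then, in the units of level $l$, the function $u_l=h_p-p\cdot x-\chi_l$ satisfies $[u_l]\le\e_l^{1/2}$ during stage $l$. After the first $M^9$ time units it satisfies $[u_l]\le M^C(\e_l+|p_l|^2)$.
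\end{lem}
\begin{proof}
Suppose $[u_l]\le\e_l^{3/5}$ on the first slab of the stage. For $l=0$ this follows from parabolic estimates. All points are regular, so by comparison $u_l+p\cdot x$ is negligibly close to the solution of the effective equation with the same data.

On the torus, the linear evolution of periodic data becomes constant up to a negligible error within $M^9$ time units. The effective solution differs from the linear one by $M^C(\e_l+|p_l|^2)$ in $[\cdot]$, by contraction.

Passing to level $l+1$ subtracts the change of reference, in which $e$ is negligible, and multiplies norms by at most $M^C$. So the new norm is at most $M^C\e_l^{2/3}\le\e_{l+1}^{3/5}$.
\end{proof}

\begin{lem}\label{gal}
At integer times, $|\bar F_2(p,p)-Q_i(p)|\le\e^{1/4}|p|^2$.
\end{lem}
\begin{proof}
Take $|p_i|=\e^{1/3}$, and let $t$ be the final time. By Lemma~\ref{chain}, in each step of the last stage after the first $M^9$, the spatial mean of $u_i$ grows by $\bar F_2(p_i,p_i)+O(\e M^C)$.

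The earlier steps and stages contribute $O(\e^{-4})$. With probability close to one, so does $\chi_i(0,t)$ after its deterministic drift is removed. This is because there are $O(\e^{-2})$ levels and all functions $e$ are negligible at that point. Hence, with probability at least $3/4$,
\[
\lambda_ih_p(0,t)=c_t+N\big(\bar F_2(p_i,p_i)+O(\e M^C)\big),
\]
where $c_t$ is deterministic and independent of $p$. The same holds with $p=0$.

The noise is white in time and homogeneous in space. So $h_p(x,t)$ has the law of $h_0(x+2tQp,t)+p\cdot x+tQ(p)$. Comparing medians at $x=0$ gives $|\bar F_2(p_i,p_i)-Q_i(p_i)|\le\e M^C$.
\end{proof}

\subsection{End of the induction}
Follow the observables of level $i$ on the torus of side $M^{C_1}L_i$, and let $l$ be the logarithm of that side. By Lemma~\ref{loop}, they differ from $\nu_i$ and $D_i:=\e_i^2\lambda_i^{-3}$ by a relative error $O(\e^2M^C)$. Their increments can be computed within a single level, and then the constants $c_1,c_2$ cancel.

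Define $\lambda,\e,\sa$ and $\Theta=\lambda D$ from these observables, and interpolate linearly in $l$. Using $\det Q_i=-1$ we obtain
\begin{equation}\label{flow}
\frac{d\ln\e^2}{dl}=-\frac{\e^2}{4\pi},\qquad\frac{d\sa}{dl}=-\frac{\e^2}{8\pi}\sa(1+\sa^2),\qquad\frac{d\ln\Theta}{dl}=\frac{\e^2\sa^2}{4\pi},
\end{equation}
each up to an error $O(\e^{2+\delta})$. Up to the same error, the logarithmic derivative of the unimodular matrix $\lambda\nu$ is bounded by $C\e^2|\sa|\sqrt{1+\sa^2}$.

The first equation gives $\e^{-2}\asymp\sigma^{-2}+l$, and $\e^{-2}\sim l/4\pi$ as $l\to\infty$. So the errors have total integral $O(\sigma^\delta)$. The second equation then gives
\[
\int\e^2|\sa|(1+\sa^2)\,dl\le8\pi|\sa(0)|+o(1),\qquad\sa\to0 .
\]
Thus $\lambda\nu$ and $\ln\Theta$ have bounded total variation, with a bound that depends only on $Q$. In particular $\Theta\asymp\sigma^2$, and $\lambda=\e/\sqrt\Theta\ge\e$.

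This proves part (a) of Proposition~\ref{main} at the new level. Lemma~\ref{gal} restores \eqref{norm}, and the induction is complete.

Since $\det\nu_i=\Theta_i/\e_i^2$, we also obtain the limits
\begin{equation}\label{lim}
\frac{\nu_i}{\sqrt{\ln L_i}}\to\nu,\qquad\frac{D_i}{\sqrt{\ln L_i}}\to D,\qquad\det\nu=\frac\Theta{4\pi},\quad D=\Theta\sqrt{\det\nu},
\end{equation}
where $\Theta$ now denotes the limiting value. Together with $\sa\to0$, this gives \eqref{univ}.

\section{The stationary solution and its scaling limit}\label{s6}
In the original units we can write
\begin{equation}\label{inc}
\chi_{i+1}-\chi_i=v_it+g_i+e_{i+1}.
\end{equation}
Here $v_i$ is deterministic with $|v_i|\le M^C/\tau_i$, and $g_i$ has norm at most $M^C$ in the metric of level $i+1$. The function $e_i$ vanishes unless $i$ is a base level.

\subsection{Heights inside bad clusters}
\begin{lem}\label{amp}
At every base level, $\E\,e_i(z)^2\le\e_i^{10}$.
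\end{lem}
\begin{proof}
The value $e_i(z)$ is negligible unless a point of the previous base level near $z$ is bad. That event has probability at most $\bM^{-990}$. So it suffices to prove $\|e_i(z)\|_4\le\bM^{10}$.

Replace each $v_lt$ in \eqref{inc} by $v_l(t-t_z)$, where $t_z$ is the time of $z$. If $z$ is not sparse, then $e_i(z)=0$. If it is, then $\chi_i(z)$ equals, up to $O(1)$, the nonlinear expectation of $\chi_i-e_i$ under the rule of level $i$. Let $V_s$ be the corresponding value process. We show that $\|V_0\|_4\le\bM^7$. Induction on $i$ then bounds $\|\chi_i(z)\|_4$, and hence $\|e_i(z)\|_4$.

\emph{Shells.} Below, $l<i$ runs over base levels, $l^+=l+I$, and distances are parabolic, in the units of level $l$. Put $N=\lceil\e_l^{-3}\rceil$. Call $l$ \emph{thin} if its bad points within distance $\bM^2$ of $z$ can be covered by $N$ balls of radius $3R^2$. By independence this fails with probability at most $e^{-N}$.

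If $l$ is thin, there is a radius $D_l\in[NW^2,\e_l^{-7}]$ such that the sphere of that radius about $z$ is at distance at least $NW^2$ from the bad points. Let $\theta_l$ be the first end of a level-$l$ step outside this sphere, and let $\theta_i$ be the final time. These times increase with $l$. Put
\[
\mathcal A_l=\operatorname*{ess\,sup}|V_{\theta_l}-\chi_l(X_{\theta_l})|,\qquad\mathcal A_i=0,
\]
where the supremum is over the Brownian path. We claim that $\mathcal A_l\le\mathcal A_{l^+}+\bM^6$ when $l$ and all higher base levels below $i$ are thin.

\emph{Corridors.} Center the coordinates at $X_{\theta_l}$. Choose a unit $n$ in the cone and a speed $|\gamma'|\le1/W$ so that $\rho=n\cdot y-\gamma's$ has modulus at least $W^{3/2}$ at all the bad points. This is possible because each ball excludes a fraction $O(W^{-1/2}/N)$ of the pairs $(n,\gamma')$.

By Lemmas~\ref{taylor} and \ref{wall}, the function
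\[
\sL_\eta(W-\rho)+\sL_\eta(W+\rho)+Cs/W^2
\]
is a barrier at level $l$, and it is infinite outside the corridor $|\rho|<W$. Inside the corridor $e_{l^+}$ is bounded in the units of level $l$, by Lemma~\ref{heal}. So there $|\chi_{l^+}-\chi_l|\le\bM^5$. The time until $\theta_{l^+}$ is at most $\bM^4$. The comparison principle proves the claim.

\emph{Conclusion.} Let $l$ be the lowest base level such that it and all higher ones below $i$ are thin, with $l=i$ if there is none. Comparing with constants bounds $|V_0-V_{\theta_l}|$ and $|\chi_l|$ by a fixed power of $\bM_lL_l$, times a local supremum of $1+|Y|+|\nabla Y|^2+|Y^\flat|$. For $l=0$ the bound is $\bM$ times that supremum.

The value $l>0$ occurs with probability at most $\exp(-c\e_l^{-3})$, while $\ln L_l\le C\e_l^{-2}$. Summing over $l$ gives the fourth moment bound.
\end{proof}

\subsection{Construction of the solution}
By the Borel--Cantelli lemma, near any fixed compact set the functions $e_i$ are eventually negligible. Such a set eventually lies in one slab. There the oscillation of $g_i$ is at most $M^C(L_i^{-1/2}+\kappa)$, up to a random constant. This is summable, since $\e_i^{-2}\ge ci$. Therefore
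\[
h(z)=\lim_{i\to\infty}\big(\chi_i(z)-\chi_i(0)\big)
\]
exists locally uniformly, almost surely. The grids have a translation invariant law, so $h$ has stationary increments, jointly with $\xi$.

To see that $h$ is a solution, use Lemma~\ref{chain} with $p=0$, placing the origin in the middle of stage $i$. In that stage, apart from its first $M^9$ time units, use the periodization of our white noise from the central period. Before that use auxiliary noise, conditioned on the earlier stages being perfect.

The result is an exact solution $h^{(i)}$ that is driven by $\xi$ near the origin and does not anticipate the noise there. With probability tending to one, $[h^{(i)}-\chi_i]\le1$ at level $i$. So $h^{(i)}-h^{(i)}(0)\to h$ locally uniformly in probability. The identity $h=\cE_\theta[h(X_\theta)]$ passes to the limit, and so does the independence of the past from the future noise. Thus $h$ is a stationary solution.

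\subsection{Proof of Theorem~\ref{thm2}}
Let $\varphi$ be a Schwartz function of integral zero, and $\varphi_L=L^{-2}\varphi(\cdot/L)$. Test each term of \eqref{inc} against $\varphi_L$. Constants and means drop out.

Finite range of dependence and Lemma~\ref{amp} bound the $L^2$ norm of the term $e_l$ by $\e_l^5\min(1,R^2L_l/L)$. The sum over $l$ tends to zero. The term $g_l$ is bounded in $L^2$ by
\[
M^C\min\big(R^2L_{l+1}/L,\ (L/L_l)^{1/2}+\kappa\big),
\]
and the term $Y$ by $C/L$.

Choose $i$ with $M^{C_3}\le L/L_i\le M^{C_3+2}$, where $C_3$ is a large constant independent of $\delta$. Up to an error that vanishes in $L^2$, only the levels from $i$ to $i+2C_3+4$ contribute.

By \eqref{Fnew}, to first order each of these $g_l$ is the linear evolution of the field $\tilde F_0$ of level $i$ over a time interval. The intervals for successive $l$ are adjacent. Hence, in the units of level $i$,
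\[
\sum_lg_l(\cdot,t)=\tilde F_0(\cdot,t)+\sum_{t_*<m\le t-1}e^{(t-m)\Delta}\tilde F_0(\cdot,m)+O(\e^2M^C),
\]
where $t-t_*\gg(L/L_i)^2$.

The field $\tilde F_0/\e_i$ is centered, bounded by $M^a$, has dependence range $2R^2$, and has integrated covariance one. Since $L/L_i\ge M^{C_3}$, Lyapunov's central limit theorem applies to its weighted sums, and their covariances converge as well.

So the tested field is asymptotically the stationary solution of the linear equation with coefficients $\nu_i$ and $D_i$. The scaling of the theorem divides both by $\sqrt{\ln L}$. As $\ln L_i\sim\ln L$, the limits \eqref{lim} give \eqref{ew}. The relations \eqref{univ} were proved above. \qed

\subsection{Proof of Theorem~\ref{thm1}}
By Lemma~\ref{amp} and the bounds on $g_i$, the increments of $h(\cdot,0)$ are square integrable. Let $\mathsf S$ be their spectral measure.

Apply Theorem~\ref{thm2} to test functions whose Fourier transforms are supported in annuli. It shows that the image of $\mathsf S$ under $k\mapsto Lk$ converges vaguely on $\R^2\setminus\{0\}$ to
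\[
\frac{D}{2\,k\cdot\nu k}\,\frac{d^2k}{(2\pi)^2}.
\]
It also shows that $h$ has no random linear part. In particular, the mass of the annulus $\{s\le|k|\le2s\}$ tends to $\Theta\ln2/(4\pi)$ as $s\to0$.

Now sum $\int2(1-\cos k\cdot x)\,\mathsf S(dk)$ over dyadic annuli. Those with $s\lesssim1/|x|$ contribute $O(1)$ in total, and so does the region $|k|\ge1$. On an annulus with $1/|x|\ll s\ll1$, the cosine averages out, because the limiting measure has a density. The sum is therefore $(1+o(1))\frac{\Theta}{2\pi}\ln|x|$. \qed

\end{document}
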